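\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\P}{\mathbb P}
\renewcommand{\O}{\mathcal O}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\tX}{\widetilde X}
\newcommand{\bX}{\overline X}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}
\title[Birational maps of simple type]{Local normal forms for birational maps of simple type in arbitrary characteristic}
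\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, up to \'etale local isomorphism, the K-equivalent birational maps which are resolved by one smooth blowup on each side. The classification holds in every dimension and every characteristic: such a map is locally the product of an affine space and a model from Kanemitsu's eight families. If K-equivalence is weakened to isomorphism in codimension one, the same result holds with ten families of models.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

We work over an algebraically closed field $k$ of any characteristic. Varieties are irreducible and quasi-projective. We write $\P(V)$ for the bundle of lines in a vector bundle $V$, and call it a $\P^n$-\emph{bundle} when $V$ has rank $n+1$. A $\P^n$-\emph{fibration} is any smooth projective morphism with fibres $\P^n$. A \emph{homogeneous} variety is a quotient $G/P$ by a reduced parabolic subgroup.

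Our subject is a birational map $\theta:X_1\dashrightarrow X_2$ of smooth varieties with the following two properties.
\begin{enumerate}
\item There are smooth closed subvarieties $P_1\subset X_1$ and $P_2\subset X_2$, of codimensions $a+1\ge2$ and $b+1\ge 2$, whose blowups $\varphi_i:\tX\to X_i$ have the same source and satisfy $\theta\circ\varphi_1=\varphi_2$.
\item The map $\theta$ does not extend to an isomorphism.
\end{enumerate}
Following Li \cite{Li}, we say that $\theta$ is of \textbf{simple type} if in addition $\varphi_1^*K_{X_1}=\varphi_2^*K_{X_2}$. We say that $\theta$ is \textbf{small} if it is an isomorphism in codimension one, that is, if $\varphi_1$ and $\varphi_2$ have the same exceptional divisor. The maps of simple type are exactly the small maps with $a=b$ (Lemma \ref{small}).

Examples are built from varieties $W$ with a $\P^a$-bundle $p_1:W\to Y_1$ and a $\P^b$-bundle $p_2:W\to Y_2$. We shall need the following ones. The number $d_i$ is the degree of $K_{W/Y_i}$ on a line in a fibre of the other projection.
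\begin{equation}\label{table}
\begin{array}{l|c|c}
W&(a,b)&(d_1,d_2)\\ \hline
\P^a\times\P^b&(a,b)&(0,0)\\
A_{a+1}(1,a+1)&(a,a)&(1,1)\\
A_{a+b}(b,b+1)&(a,b)&(a,b)\\
B_{b+1}(b,b+1),\ b\ge2&(1,b)&(1,2b)\\
B_3(1,3)&(3,2)&(2,2)\\
C_n(b,b+1)&(2n-2b-1,b)&(2n-2b,b)\\
D_{a+1}(a,a+1),\ a\ge3&(a,a)&(a-1,a-1)\\
F_4(2,3)&(2,2)&(2,4)\\
G_2(1,2)&(1,1)&(3,1)\\
G_2^\dagger&(2,2)&(2,2)
\end{array}
\end{equation}

1. \emph{Homogeneous examples.} For a Dynkin diagram $\mathsf D$, the symbol $\mathsf D(i,j)$ denotes the homogeneous variety with marked nodes $i,j$ in Bourbaki's numbering. It projects to $Y_1=\mathsf D(i)$ and $Y_2=\mathsf D(j)$.

2. \emph{The example $G_2^\dagger$} \cite{Ot,Ka}. The second base of $B_3(1,3)$ is a quadric $Q^6$ in the projectivized spin representation. In the weight coordinates $z_I$, $I\subset\{1,2,3\}$, its equation is $\sum_{I\ni 1}\pm z_Iz_{I^c}=0$. The hyperplane $z_\emptyset+z_{123}=0$ cuts out a smooth quadric $Q^5$, and $G_2^\dagger$ is the preimage of this quadric in $B_3(1,3)$. Both projections are $\P^2$-bundles, because $Q^5$ contains no $\P^3$.

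For $W$ in \eqref{table}, let $L$ be the line bundle of degree one on the lines in the fibres of both projections. The \emph{local model} of $W$ is the diagram formed by
\[
\tX^W=\Spec_W\bigoplus_{j\ge0}L^j,\qquad X_i^W=\Spec_{Y_i}\Sym(p_{i*}L),\qquad \bX^W=\Spec\bigoplus_{j\ge0}H^0(W,L^j)
\]
and the natural maps $\tX^W\to X_i^W\to\bX^W$. The first map is the blowup of the zero section, so $X_1^W\dashrightarrow X_2^W$ is small. One may ask whether every small map looks locally like one of these. We prove that it does.

\begin{theorem}\label{main}
Let $\theta$ be of simple type or, more generally, small. Up to exchanging the indices $1$ and $2$, there are an entry $W$ of \eqref{table}, a smooth variety $C$ and an algebraic space $\bX\supset C$ with the following properties.
\begin{enumerate}
\item There are proper morphisms $X_i\to\bX$, compatible with $\theta$, which induce smooth surjections $P_i\to C$ and isomorphisms $X_i\setminus P_i\simeq\bX\setminus C$.
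\item Every closed point of $C$ has an \'etale neighbourhood $U\to \bX$ with an \'etale morphism $U\to\bX^W\times\mathbb A^{\dim C}$ such that the pullbacks to $U$ of the diagrams
\[
X_1\leftarrow\tX\to X_2\qquad\text{and}\qquad X_1^W\leftarrow\tX^W\to X_2^W
\]
are isomorphic.
\end{enumerate}
The maps of simple type correspond to the eight families with $a=b$.
\end{theorem}

The earlier classifications concern complex projective varieties. Li \cite{Li} classified maps of simple type in dimension at most $5$. Kanemitsu \cite{Ka} constructed the base $C$, found the eight families, and reached dimension $8$. Rampazzo and Zhang \cite[Theorems A and B]{RZ} proved that, in every dimension, the exceptional divisor of a map of simple type is an \'etale locally trivial family of one of Kanemitsu's varieties. For arbitrary $(a,b)$, Occhetta, Romano and Sol\'a Conde \cite{ORS} classified varieties of Picard number two with two mutually uniform projective bundle structures. Theorem \ref{main} goes beyond these classifications in three ways. It determines the map on a neighbourhood of the exceptional divisor, and not only the divisor. It holds in all characteristics, including $2$ and $3$. Finally, it allows $a\ne b$ with no uniformity assumption.

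The article is organized as follows. In Section 2 we deduce Theorem \ref{main} from a classification of the varieties $W$, Theorem \ref{class}. Section 3 proves the bound $d_1d_2<(a+1)(b+1)$, and Sections 4--6 carry out the classification. For $k=\C$ and $a=b$ the bound is \cite[Lemma 2.4]{RZ}. That proof also averages the roots of the Grothendieck relation, but ours proceeds through a complete intersection property. The study of lines and their lifts in Section 4 parallels \cite[\S\S2.5--2.7]{RZ}. The proof in \cite{RZ} relies on several results over $\C$: the classification of Mukai pairs of large rank, Araujo's theorem on linear varieties of minimal rational tangents, and \cite{ORS}. We use only the two recognition theorems quoted in Theorem \ref{recog}, one of which comes from a preprint of Grojnowski and Shepherd-Barron \cite{GS}.

\section{Proof of the main result}

The first half of the next lemma is \cite[Lemma 2.1]{Li}.

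\begin{lemma}\label{small}
The map $\theta$ is of simple type if and only if it is small and $a=b$. If $\theta$ is small with exceptional divisor $E$, then no curve is contracted by both projections $p_i:E\to P_i$.
\end{lemma}

\begin{proof}
Let $E_i$ be the exceptional divisor of $\varphi_i$. K-equivalence means that $aE_1\sim bE_2$. In that case the lines contracted by $\varphi_1$ have negative degree on $E_2$, so $E_1=E_2$ and $a=b$. The converse is clear.

If a curve is contracted by both $p_i$, then for degree reasons each $p_i$ contracts all fibres of the other. By rigidity $\theta$ is then an isomorphism.
\end{proof}

\begin{definition}\label{def}
Let $E$ be a smooth variety with a $\P^a$-bundle $p_1$ and a $\P^b$-bundle $p_2$, where $a,b\ge1$, such that no curve is contracted by both. An \emph{$i$-line} is a line in a fibre of $p_i$. The \emph{chain class} of a point is the set of points joined to it by chains of such lines. We call $E$ a \emph{double bundle} if it is projective and consists of a single chain class.
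\end{definition}

\begin{lemma}\label{chain}
Every chain class $W\subset E$ is a smooth projective subvariety, hence a double bundle. Its normal bundle is trivial on the fibres of $p_1$ and $p_2$.
\end{lemma}

\begin{proof}
Fix $w\in W$. Put $\Theta_0=\{w\}$ and $\Theta_{j+1}=\Theta_j\times_{p_i(E)}E$, where $i$ alternates between $1$ and $2$, and map $\Theta_{j+1}$ to $E$ by the last factor. Each $\Theta_j$ is a tower of projective bundles. The images form an increasing sequence of irreducible projective subvarieties with union $W$, so $\Theta_j\to W$ is surjective for large $j$.

Give $W$ and $Y_i=p_i(W)$ their reduced structures. Then $W=p_i^{-1}(Y_i)$ as schemes. The singular locus of $W$ is therefore a union of fibres of each $p_i$, and so it is empty. The normal bundle of $W$ is the pullback of that of $Y_i$.
\end{proof}

The following theorem is proved in Sections 3--6.

\begin{theorem}\label{class}
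Up to exchanging the projections, every double bundle appears in \eqref{table}.
\end{theorem}

To apply it we need some cohomology. The argument with roots below follows Demazure's treatment of the untwisted tangent bundle \cite{De}.

\begin{proposition}\label{vanish}
Let $W$ be an entry of \eqref{table}.
\begin{enumerate}
\item $H^1(W,L^j)=H^1(W,T_W\otimes L^j)=0$ for all $j\ge0$.
\item A vector bundle on $W$ which is trivial on the fibres of $p_1$ and $p_2$ is trivial.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Write $H^i(\nu)$ for the cohomology of the line bundle of weight $\nu$ on $G/B$. The following facts hold in every characteristic \cite[II.4.5, II.5.4, II.14.20]{Ja}, where $\alpha$ is a simple root.
\begin{itemize}
\item For dominant $\nu,\nu'$ we have $H^{>0}(\nu)=0$, and $H^0(\nu)\otimes H^0(\nu')\to H^0(\nu+\nu')$ is onto.
\item If $\langle\nu,\alpha^\vee\rangle=-1$, then all $H^i(\nu)$ vanish.
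\item If $\langle\nu,\alpha^\vee\rangle=-n$ with $n\in\{2,3\}$, then $H^i(\nu)\simeq H^{i-1}(\nu+(n-1)\alpha)$.
\end{itemize}

We claim that $H^{\ge2}(\lambda+\beta)=0$ for every dominant $\lambda$ and every root $\beta$. We may assume that $\langle\lambda+\beta,\alpha^\vee\rangle=-n$ with $n\in\{2,3\}$ for some simple $\alpha$. Put $\gamma=\beta+(n-1)\alpha$. Either $\beta=-\alpha$ and $\gamma=0$, or $\gamma$ is an interior member of an $\alpha$-string and hence a short root. In the second case $\gamma+\alpha$ is a root, so $-\gamma$ is not simple. In both cases $\gamma$ pairs to at least $-1$ with every simple coroot. Thus $H^{>0}(\lambda+\gamma)=0$, and the claim follows.

The pullback of $T_{G/P}$ to $G/B$ is a quotient of a trivial bundle. The kernel is filtered by line bundles whose weights are roots or zero. Hence
\begin{equation}\label{nef}
H^{>0}(G/P,M)=H^{>0}(G/P,T_{G/P}\otimes M)=0\quad\text{for every nef line bundle }M.
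\end{equation}
This settles the homogeneous entries.

Now let $W=G_2^\dagger\subset W'=B_3(1,3)$. Let $x,y$ be the hyperplane classes of the two bases of $W'$. Then $L=\O(x+y)$, and $W$ is cut out by the section $s=z_\emptyset+z_{123}$ of $\O(y)$. The bundles $L^j(-y)$ and $T_{W'}\otimes L^j(-y)$ on $W'$ have no higher cohomology. For $j\ge1$ this is \eqref{nef}. For $j=0$, note that $\O(-y)$ is acyclic and that $Rp_{1*}T_{W'}(-y)$ is the spinor bundle $S=(p_{1*}\O(y))^\vee$. The latter is acyclic because $S\simeq S^\vee(-1)=Rp_{1*}\O(y-x)$. Consequently $H^1(W,L^j)=H^1(W,T_{W'}|_W\otimes L^j)=0$.

By the normal sequence, it remains to show that
\[
H^0(W',T_{W'}\otimes L^j)\longrightarrow H^0(W,L^j(y))
\]
is onto. For $j=0$ the target is spanned by the $z_I$, modulo $s$. The six short root vectors send $s$ to the $\pm z_I$ with $|I|=1,2$. The cocharacter of the adjoint group which scales the coordinates $z_I$ with $1\in I$ contributes $z_{123}$. So the map is onto for $j=0$. The general case follows, because $H^0(W',\O(y))\otimes H^0(W',L^j)$ surjects onto $H^0(W',L^j(y))$, and this surjects onto $H^0(W,L^j(y))$.

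(2) Suppose that a bundle on $G/B$ is trivial on the fibres of all the elementary $\P^1$-fibrations. By induction along the tower, it becomes trivial on a Bott--Samelson resolution of $G/B$. It is then trivial by the projection formula. This proves (2) for homogeneous $W$. It also shows that a bundle on $\P^n$ or $Q^5$ which is trivial on all lines is trivial.

For $G_2^\dagger$, the given bundle descends to $Y_1=Q^5$. On a line of $Q^5$ the globally generated bundle $p_{1*}\O_W(y)$ has rank $3$ and degree $2$, so it has a trivial quotient. Hence every line is the image of a $2$-line, and we are done.
\end{proof}

Here is the relative version of Theorem \ref{class}.

\begin{proposition}\label{relative}
Let $E$ be as in Definition \ref{def}. There is a smooth projective morphism $g:E\to C$ onto a smooth variety whose fibres are the chain classes. All fibres are the same entry of \eqref{table}. In particular, if $E$ is projective of Picard number two, then $E$ appears in \eqref{table}.
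\end{proposition}

\begin{proof}
Let $W$ be a chain class. By Theorem \ref{class} and Proposition \ref{vanish}, the bundle $N_{W/E}$ is trivial and has $H^1=0$. So $[W]$ has a smooth affine neighbourhood $U$ in the Hilbert scheme of $E$ such that the universal family $\mathcal W\to U$ is smooth with connected fibres and $\mathcal W\to E$ is \'etale.

A fibre $F\subset W$ of $p_i$ has trivial normal bundle in $\mathcal W$, so its deformations cover a neighbourhood of $F$ in $\mathcal W$. Each deformation lies in a fibre of $\mathcal W\to U$, and for degree reasons it maps onto a fibre of $p_i$. After shrinking $U$, every $\mathcal W_t$ is therefore a union of fibres of $p_1$ and also of $p_2$. The towers $\Theta_j$ vary in a smooth family with their base point, and surjectivity of $\Theta_j\to\mathcal W_t$ is an open condition. So $\mathcal W_t$ is a chain class for $t$ near $[W]$.

Thus the chain classes form a smooth open subscheme $C$ of the Hilbert scheme. Its universal family is \'etale and bijective over $E$, hence isomorphic to $E$. Finally, the numbers $a,b,d_1,d_2,\dim W$ are constant on $C$, and they determine the entry.
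\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{relative} to the exceptional divisor $E$. By rigidity, $g$ factors through smooth morphisms $P_i\to C$. The bundle $\O_E(-E)$ restricts to $L$ on each fibre $W$ of $g$. So it is $g$-ample, and $R^1g_*\O_E(-jE)=0$ for $j\ge0$. Under these hypotheses, Artin's contraction theorem \cite[Theorems 3.1 and 6.2]{Ar2} gives a proper morphism from $\tX$ to a normal algebraic space $\bX$ which restricts to $g$ on $E$ and is an isomorphism elsewhere. It factors through both $X_i$. This proves (1).

Fix $c\in C$, and put $W=g^{-1}(c)$ and $m=\dim C$. We linearize the completion $\mathfrak X$ of $\tX$ along $W$ by Grauert's method \cite{Gr}. Let $I$ be the ideal of $W$ in $\tX$. The conormal sequence $0\to L\to I/I^2\to\O_W^m\to0$ splits, so each $I^j/I^{j+1}$ is a sum of nonnegative powers of $L$. Hence
\[
H^1(W,T_W\otimes I^j/I^{j+1})=0,\qquad H^1(W,I^j/I^{j+1})=0 .
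\]
By the first vanishing, the identity of $W$ extends order by order to a retraction $\sigma:\mathfrak X\to W$. By the second, there is an isomorphism $\sigma^*L\simeq\O_{\mathfrak X}(-E)$, and a frame of $\O^m_W$ lifts to functions $t_1,\dots,t_m$ on $\mathfrak X$. The retraction $\sigma$, the map $\sigma^*L\to\O_{\mathfrak X}$ and the $t_i$ define a morphism $\mathfrak X\to\tX^W\times\mathbb A^m$. It is the identity on $W$ and an isomorphism on conormal bundles. So it identifies $\mathfrak X$ with the completion of the target along $W\times\{0\}$.

By the theorem on formal functions, the completion of $X_i$ along $Y_i$ is $(Y_i,p_{i*}\O_{\mathfrak X})$, and $R=\widehat\O_{\bX,c}$ equals $H^0(\mathfrak X,\O)$. The same holds for the model. Thus the two formal diagrams are isomorphic. By Grothendieck's existence theorem they are isomorphic over $\Spec R$.

A morphism to $\bX^W\times\mathbb A^m$ together with an isomorphism of the pulled back diagrams is a datum of finite presentation. By Artin approximation \cite[Theorem 1.12]{Ar1}, such a datum exists on an \'etale neighbourhood $U$ of $c$ and agrees with the formal one modulo $\mathfrak m_c^2$. The resulting morphism $U\to\bX^W\times\mathbb A^m$ is an isomorphism on the completed local rings at $c$. It is therefore \'etale after shrinking $U$.
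\end{proof}

\section{A bound for the degrees}

From now on $W$ is a double bundle with projections $p_i:W\to Y_i$, and $T_i=T_{W/Y_i}$. Let $A$ be the graded ring of cycles on $W$ modulo numerical equivalence, with coefficients in $\C$. Let $A_i\subset A$ be the corresponding ring of $Y_i$. A class of positive degree in $A_1\cap A_2$ pulls back to zero on every $\Theta_j$, by induction on $j$. Since $\Theta_j\to W$ is surjective for large $j$, we obtain
\begin{equation}\label{inv}
A_1\cap A_2=\C .
\end{equation}
In degree one this shows that $\rho(W)=2$ and $\rho(Y_i)=1$. Let $x\in A_1$ and $y\in A_2$ be the nef rational classes which have degree one on $2$-lines and on $1$-lines respectively. Then $A$ is free over $A_1$ on $1,y,\dots,y^a$, and free over $A_2$ on $1,x,\dots,x^b$. We have
\[
c_1(T_1)=(a+1)y-d_1x,\qquad -K_{Y_1}=(b+1+d_1)x,
\]
and symmetrically for $p_2$.

Write $W=\P(V)$ over $Y_1$, and let $\ell$ be a $2$-line. Since $y$ is nef and vanishes on $\ell$, we have, after twisting $V|_\ell$,
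\begin{equation}\label{type}
V|_\ell\simeq\O\oplus T_1|_\ell,\qquad T_1|_\ell\simeq\bigoplus_{j=1}^a\O(-m_j),\qquad m_j\ge0,\quad \sum m_j=d_1 .
\end{equation}
We call $(m_1,\dots,m_a)$ the \emph{type} of $\ell$, and use exponents for repeated entries. The type of a $1$-line is defined in the same way; it has length $b$ and sum $d_2$.

\begin{proposition}\label{bound}
$d_1d_2<(a+1)(b+1)$.
\end{proposition}

\begin{proof}
Put $r=\max(a,b)+1$. In this proof we replace $A,A_1,A_2$ by the subalgebras generated by their elements of degree at most $r$. This preserves \eqref{inv} and the two bases.

\emph{Step 1: lifting to a polynomial ring.} Choose a graded polynomial ring $S_1'$ which surjects onto $A_1$ and has variables of degrees in $[1,r]$. Include variables $c_1,\dots,c_{a+1}$ which map to the coefficients of the monic equation of $y$ over $A_1$. Then
\[
S'=S'_1[y]/(y^{a+1}+c_1y^a+\dots+c_{a+1})
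\]
is again a polynomial ring, and it surjects onto $A$. Construct $S''\supset S_2''$ in the same way from $A_2$, and let $S=S'\otimes S''\to A$ be the product map.

Subtract from each variable of $S''$ an element of $S'$ with the same image in $A$. This gives $S=S'[\mathbf z]$, where the variables $\mathbf z$ map to zero. Put $S_1=S_1'[\mathbf z]$, and define $S_2$ symmetrically. Then $S_i$ surjects onto $A_i$, and $S$ has an $S_i$-basis lifting our $A_i$-basis of $A$. So the kernel $I$ of $S\to A$ satisfies $I=I_1S=I_2S$, where $I_i=I\cap S_i$.

\emph{Step 2: $A$ is a complete intersection.} By flatness, $I/I^2=(I_i/I_i^2)\otimes_{A_i}A$. Each Fitting ideal of $I/I^2$ is thus extended from both $A_1$ and $A_2$. If it is nonzero, its part of lowest degree lies in $A_1\cap A_2$, so it is the unit ideal. Hence $I/I^2$ is free over $A$. An ideal of a regular local ring with free conormal module is generated by a regular sequence \cite{Va}. So the minimal homogeneous generators of $I$ form a regular sequence.

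\emph{Step 3: a deformation with more than one point.} Let $g_1,\dots,g_s$ be the minimal generators of the largest degree $m$. The Hilbert series of $A$ is
\[
\prod_f(1-t^{\deg f})\Big/\prod_z(1-t^{\deg z}),
\]
where $f$ runs over the minimal generators and $z$ over the variables of $S$. It is divisible by $1+t+\dots+t^{r-1}$. So there are more generators than variables of degree divisible by $r$. As all variables have degree at most $r$, we conclude that $m\ge r\geq 2$ and that fewer than $s$ variables have degree divisible by $m$.

Let $B$ be the quotient of $S$ by the generators of degree less than $m$, and let $B_i$ be the image of $S_i$. The ideal we divided by is extended from each $S_i$, so $B$ is free over $B_i$ on the same basis as before. Moreover $g_j\in B_1\cap B_2$, and $B\to A$ is bijective in degree one. By Step 2 the ring $B$ is finite and free over $\C[g_1,\dots,g_s]$, and so are its direct summands $B_i$.

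The $m$-th roots of unity act on $\Spec B$ and preserve each fibre of $\Spec B\to\C^s$. Their fixed locus has dimension less than $s$. So some fibre $\Spec B_t$ has at least two points. The kernel of $B_{1,t}\oplus B_{2,t}\to B_t$ has dimension one for $t=0$, by \eqref{inv}. By semicontinuity and the grading, $B_{1,t}\cap B_{2,t}=\C$ for every $t$.

\emph{Step 4: the maximum principle.} Form the bipartite graph whose vertices are the points of $\Spec B_{1,t}$ and $\Spec B_{2,t}$, and whose edges are the points of $\Spec B_t$. It has at least two edges. It is connected, since otherwise $B_{1,t}\cap B_{2,t}$ would contain a nontrivial idempotent. The class $x$ is a function on the first set of vertices, and $y$ is a function on the second.

Put $\lambda_1=d_1/(a+1)$ and $\lambda_2=d_2/(b+1)$. The trace of $y$ over $B_1$ is $d_1x$. Hence $\lambda_1x(v)$ is an average, with positive weights, of the values of $y$ at the neighbours of $v$. In the same way $\lambda_2y(v')$ is an average of the values of $x$ at the neighbours of $v'$.

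Suppose that $\lambda_1\lambda_2\ge1$. Comparing $\max|x|$ with $\max|y|$, we find that either $x=y=0$ or $\lambda_1\lambda_2=1$. In both cases the function given by $\lambda_1x$ and $y$ on the two sets of vertices is harmonic, hence constant. But $B_t=B_{1,t}[y]=B_{2,t}[x]$, so $y$ separates the edges at $v$ and $x$ separates the edges at $v'$. Thus each vertex lies on only one edge, which is a contradiction.
\end{proof}

A \emph{line of $Y_1$} will mean a morphism $\P^1\to Y_1$ of $x$-degree one, up to reparametrization.

\begin{corollary}\label{integral}
The classes $x$ and $y$ have integral degree on every morphism $\P^1\to W$. If $d_1\le a$, then every line of $Y_1$ lifts to a $2$-line.
\end{corollary}

\begin{proof}
Let $f$ be a counterexample to the first assertion with $(x+y)\cdot f$ minimal. The other lifts of $p_i\circ f$ differ numerically from $f$ by integral multiples of an $i$-line, so they are counterexamples too. Thus $f$ is a minimal section for both projections, and $c_1(T_i)\cdot f\le0$ for $i=1,2$. By Proposition \ref{bound} this forces $x\cdot f=y\cdot f=0$, a contradiction.

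A minimal lift $f$ of a line satisfies $(a+1)\,y\cdot f\le d_1$. If $d_1\le a$, then $y\cdot f=0$.
\end{proof}

We shall recognize homogeneous varieties by the following results.

\begin{theorem}\label{recog}
Let $M$ be a smooth projective variety over $k$.
\begin{enumerate}
\item \textup{(\cite{GS}; for complex Fano manifolds, \cite{OSWW})} If $M$ has $\rho(M)$ distinct $\P^1$-fibrations, then $M\simeq G/B$. The Cartan matrix of $G$ consists of the degrees of the relative tangent bundles on the fibres.
\item \textup{(\cite{KK})} If $-K_M\equiv(\dim M+1)H$ for an ample line bundle $H$, then $M$ is a projective space.
\end{enumerate}
\end{theorem}

A contraction of $G/B$ is homogeneous. Whether a homogeneous variety is a projective space can be read from its marked diagram, independently of $k$. So the homogeneous double bundles are the first nine rows of \eqref{table}, as in \cite[Remark 3.3]{ORS}. The idea of passing to flag bundles in Lemma \ref{uniform} also comes from \cite{ORS}.

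\begin{lemma}\label{contact}
Let $V$ be a vector bundle of rank $n+1\ge3$, and let $H$ be a subbundle of corank one in the relative tangent bundle of $\P(V)$. Then $V$ has a symplectic form with values in a line bundle, and $H$ is the bundle of tangent directions to isotropic lines.
\end{lemma}

\begin{proof}
On a fibre, $H$ is given by a nowhere vanishing section of some $\Omega_{\P^n}(m)$ with $m\ge2$. Since $c_n(\Omega(m))=((m-1)^{n+1}+(-1)^n)/m$, we have $m=2$. The nowhere vanishing sections of $\Omega(2)$ are the nondegenerate alternating forms. Now take direct images.
\end{proof}

\begin{lemma}\label{uniform}
The variety $W$ is homogeneous in each of the following cases.
\begin{enumerate}
\item All $2$-lines have type $(m^a)$ and all $1$-lines have type $(n^b)$, for some $m,n$.
\item All $2$-lines have type $(1^a)$ and all $1$-lines have type $(1^{b-1},2)$.
\end{enumerate}
In \textup{(1)} it is enough that $\rho(W)=2$ and that $p_1,p_2$ are distinct fibrations in projective spaces.
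\end{lemma}

\begin{proof}
(1) The variety $M=\Fl(T_1)\times_W\Fl(T_2)$ has Picard number $a+b$. The factor $\Fl(T_1)$ is the complete flag bundle of $p_1$, so it has $a$ $\P^1$-fibrations over $Y_1$. The algebra $\mathcal End(T_2)$ is trivial on the fibres of $p_1$, so $\Fl(T_2)$ is the pullback of a flag bundle over $Y_1$. Hence these $a$ fibrations lift to $M$. By symmetry there are $b$ more, and Theorem \ref{recog}(1) applies.

(2) We may assume $b\ge2$. On the variety $\P(T_1)$ of pointed $1$-lines, the summands $\O(-1)^{b-1}$ define a subbundle of corank one in the pullback of $T_2$. Over a fibre $F$ of $p_2$ we have $\P(T_1|_F)=F\times\P^{a-1}$. By Lemma \ref{contact} we get a morphism from $\P^{a-1}$ to the variety of symplectic forms up to scalar. That variety is affine, so the morphism is constant. The subbundle therefore descends to $H\subset T_2$ on $W$.

By Lemma \ref{contact}, $p_2$ is the projectivization of a symplectic bundle. So $H$ inherits a symplectic form with values in a line bundle, and the isotropic flag bundle of $H$ is that of $p_2$. It has $(b+1)/2$ $\P^1$-fibrations over $Y_2$. Up to a twist, $H$ and its form descend to $Y_1$. We now argue as in (1), with this isotropic flag bundle in place of $\Fl(T_2)$.
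\end{proof}

\section{Classification when there is a special line}

Call an $i$-line \emph{special} if its type contains $0$, and use the same word for its image in the other base. Suppose that the type of a $2$-line $\ell$ has $s$ zeros. By \eqref{type}, the $2$-lines lifting $p_1|_\ell$ form a $\P^s$. This gives a morphism $\P^s\times\P^1\to W$ on which $y$ and $x$ are the hyperplane classes. On this product $p_1$ factors through $\P^1$, and $p_2$ factors through $\P^s$. A pencil of lifts gives a morphism $\P^1\times\P^1\to W$, which we call a \emph{quadric}. Both rulings of a quadric consist of special lines.

In this section we assume that $W$ has a special line, and that $a\ge b$. By the Euler sequences, $\ch T_1=\exp(y)\gamma_1-1$ and $\ch T_2=\exp(x)\gamma_2-1$ with $\gamma_i\in A_i$. The two tangent sequences give
\begin{equation}\label{ch}
\exp(y)\gamma_1-\exp(x)\gamma_2\in A_1+A_2 .
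\end{equation}
On a quadric the classes of degree two in $A_1+A_2$ vanish, while $xy$ does not. So the part of \eqref{ch} of degree two gives $d_1=d_2$. Call this number $d$.

If $d=0$, then $W$ is homogeneous by Lemma \ref{uniform}. We assume from now on that $d\ge1$. Then $b\ge2$, and $d\le a$ by Proposition \ref{bound}.

In degree two, $A_1^2\oplus A_2^2$ is a proper subspace of $A^2$, and $\dim A^2=\dim A_i^2+2$. Hence $A_1^2=\C x^2$ and $A_2^2=\C y^2$. Define rational numbers $e_1,e_2$ by
\[
\gamma_1=a+1-dx+(\tfrac d2-e_1)x^2+\cdots,\qquad \gamma_2=b+1-dy+(\tfrac d2-e_2)y^2+\cdots .
\]
Let $\mathcal T\to W$ be a projective threefold whose images in $Y_1$ and $Y_2$ have dimension at most two. The part of \eqref{ch} of degree three gives
\begin{equation}\label{three}
(d-e_1)\,x^2y\cdot\mathcal T=(d-e_2)\,xy^2\cdot\mathcal T .
\end{equation}

By Corollary \ref{integral}, the lines of $Y_1$ are birational onto their images and cannot degenerate. They have a projective fine moduli space $\cM$, with universal curve $\cU$. Every line lifts to a $2$-line, on which $T_W$ is globally generated. So every line is free. Hence $\cM$ is smooth and $\cU\to Y_1$ is smooth, with fibres $\cC_v$ of dimension $b+d-1$ \cite[II.3]{Ko}. Let $\psi$ be the class of $\Omega_{\cU/\cM}$.

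Let $\cG_i$ be the Grassmann bundle of $i$-lines. Its universal line is $\P(T_i)$. The surjection $\cG_2\to\cM$ induces surjections
\[
\pi:D_v=\P(T_2|_{F_v})\longrightarrow\cC_v,\qquad F_v=p_1^{-1}(v)\simeq\P^a .
\]
The class $\psi$ pulls back to the relative hyperplane class of $D_v\to F_v$, and
\begin{equation}\label{KD}
-K_{D_v}=b\psi+(a+1-d)y .
\end{equation}

We need equations for $\cG_2$ over $\cM$. Work \'etale locally near a line whose type has $s$ zeros, and twist the pullback of $V$ to $\cU$ as in \eqref{type}. Its derived direct image on $\cM$ is represented by a matrix $u:\O^{s+1}\to\O^{s+d-a}$. Over any base, a family of lifts to $2$-lines is a fibrewise nonzero section of this bundle, up to scalars. So, as schemes,
\begin{equation}\label{local}
\cG_2=\{(z,[t])\in\cM\times\P^s:\ u(z)t=0\}.
\end{equation}
In particular, the special lines have codimension at most two in $\cM$.

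\begin{lemma}\label{index}
For every $v\in Y_1$, the map $\pi$ contracts a curve, $\psi$ is ample on $\cC_v$, and $-K_{\cC_v}\equiv(b+e_1)\psi$.
\end{lemma}

\begin{proof}
Let $l\subset D_v$ be the pencil of $2$-lines through a point of $F_v$ in a plane $\Pi$. Then $\psi\cdot l=1$ and $-K_{D_v}\cdot l=b$. In K-theory, $T_{D_v}-\pi^*T_{\cC_v}$ is the class of the complex with fibres $R\Gamma(\ell,T_1)$. If $T_1|_\Pi$ is replaced by $\O(m)$ with $m\geq 0$, this class has degree $m(m+1)/2$ on $l$. By additivity, its degree for $T_1$ is $(\frac d2-e_1)-\frac d2=-e_1$. Thus $-\pi^*K_{\cC_v}\cdot l=b+e_1$.

For some $v$ the map $\pi$ contracts a curve. Then $\rho(\cC_v)=1$, and the formula for $K_{\cC_v}$ follows. It holds for all $v$, because the coefficients of $\pi^*K_{\cC_v}$ in the basis $\psi,y$ do not depend on $v$. If $\pi$ contracted no curve for some $v$, it would be an isomorphism by \eqref{local}, contrary to \eqref{KD}. So $\rho(\cC_v)=1$ for all $v$, and $\psi$ is ample.
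\end{proof}

\begin{lemma}\label{mukai}
If $e_1=d$ or $e_2=d$, then $W=A_{a+1}(1,a+1)$. This happens whenever some type has two zeros.
\end{lemma}

\begin{proof}
For the last assertion, apply \eqref{three} to $\P^2\times\P^1$.

Since $\dim\cM\ge3$, there is a curve of special lines in $\cM$. A family of quadrics over its generic point sweeps out a threefold $\mathcal T$ with $x^2y\cdot\mathcal T>0$. By \eqref{three}, $e_2=d$ implies $e_1=d$. So we may assume $e_1=d$.

By Lemma \ref{index} and Theorem \ref{recog}(2), every $(\cC_v,\psi)$ is $(\P^m,\O(1))$, where $m=b+d-1$. On the fibre of $\cU$ over a line $f$ we have
\[
T_{\cU/Y_1}\simeq\big(H^0(f^*T_{Y_1}(-1))/H^0(T_{\P^1}(-1))\big)\otimes\O(-1)\simeq\O(-1)^m .
\]
By Lemma \ref{uniform}(1), $\cU$ is homogeneous. Its fibre dimensions and its degrees are both $(1,m)$, so \eqref{table} gives $Y_1=\P^{b+d}$, with hyperplane class $x$.

It follows that $y$ is the class of a line bundle, namely of a twist of $\O_{\P(V)}(1)$ by an integral multiple of $x$. Now $\dim Y_2=a+d$ and $-K_{Y_2}=(a+d+1)y$, so $Y_2=\P^{a+d}$. Computing $\dim A$ in two ways gives $(a+1)(b+d+1)=(b+1)(a+d+1)$. Hence $a=b$.

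Put $n=a+d$. Then $A=\C[x,y]/(x^{n+1},P)$, where $P=y^{a+1}-dxy^a+\cdots$. Since $y^{n+1}=0$ in $A$, there is an identity of polynomials
\[
y^{n+1}-cx^{n+1}=P\cdot\sum_{j=0}^ds_jx^jy^{d-j}.
\]
The $s_j$ are the Segre numbers $x^{n-j}y^{a+j}\cdot W$, so $s_0=s_d=1$ and $s_1=d$. Thus $c\ne0$, and $\sum s_jt^{d-j}$ has $d$ distinct roots of absolute value one whose sum is $-d$. This forces $d=1$.

The finite map $W\to\P^n\times\P^n$ is therefore birational onto a divisor of bidegree $(1,1)$. The projections of this divisor are equidimensional, so it is the smooth incidence divisor. Hence it is isomorphic to $W$.
\end{proof}

We are left with the following situation:
\begin{equation}\label{rest}
d\geq 1,\qquad e_1\ne d,\qquad e_2\ne d .
\end{equation}
Every type then has at most one zero, so $d=a-1$ or $d=a$. Let $Z_i\subset\P(T_i)$ be the reduced locus of pointed special $i$-lines. A special line lies on a unique quadric, and exchanging the rulings gives a bijection $Z_2\to Z_1$ over $W$. It sends $(\ell,w)$ to the line $H^0(\ell,T_1)\subset T_{1,w}$, so it is a morphism by cohomology and base change. The same holds for its inverse. We write $Z$ for $Z_1\simeq Z_2$.

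Let $Z_v\subset D_v$ be the fibre of $Z$ over $v\in Y_1$. Let $h$ be the pullback to $Z_v$ of the Pl\"ucker class on the Grassmannian of lines in $F_v$. Put $y'=h-y$ and $\mu=(d-e_2)/(d-e_1)$.

\begin{lemma}\label{blowup}
Assume \eqref{rest} and $d=a$. Then $\cG_2\to\cM$ is the blowup of a smooth locus of codimension two, and $Z$ is smooth over $Y_1$ of relative dimension $a+b-2$. The number $e_1$ is a positive integer, $\mu>0$, and $\psi\equiv\mu h$ on $Z_v$. The integers $n_i=y^iy'^{\,a+b-2-i}\cdot Z_v$ satisfy
\begin{gather}
n_i=-n_{a+b-2-i},\qquad n_i=0\ \text{ for } i>a,\label{anti}\\
e_1=\mu^{b-2}n_a,\qquad ae_1-1=\mu^{b-1}\big(n_{a-1}+(b-1)n_a\big).\label{numbers}
\end{gather}
\end{lemma}

\begin{proof}
Near a special line, \eqref{local} presents $D_v$ as the hypersurface $t_0u_0+t_1u_1=0$ in $\cC_v\times\P^1$. Since $D_v$ is smooth, $du_0$ and $du_1$ are independent on $\cC_v$. This proves the first sentence. Let $\Delta_v\subset\cC_v$ be the centre of $\pi$. It is nonempty by Lemma \ref{index}, and it has positive dimension. The exceptional divisor has class
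\[
Z_v\equiv K_{D_v}-\pi^*K_{\cC_v}\equiv e_1\psi-y .
\]
Hence $e_1$ is a positive integer.

The fibres of $Z_v\to\Delta_v$ are the special lines in $F_v$. So $y$ and $y'$ are the Chern roots of a bundle of rank two on $\Delta_v$, which gives \eqref{anti}.

Over a smooth projective curve $\Gamma\to\Delta_v$, the quadrics form a threefold $\mathcal T=S_1\times_\Gamma S_2$. Here $S_1$ is the family of lines of $Y_1$ through $v$, and $S_2$ is the family of lines in $F_v$. The marked section of $S_1$ is contracted and has square $-\psi\cdot\Gamma$. Therefore
\[
x^2y\cdot\mathcal T=x^2\cdot S_1=\psi\cdot\Gamma,\qquad xy^2\cdot\mathcal T=y^2\cdot S_2=h\cdot\Gamma .
\]
By \eqref{three} we get $\psi\equiv\mu h$, and so $\mu>0$. Finally, on $D_v$ we have $y^a\psi^{b-1}=1$ and $y^{a-1}\psi^b=a$. Intersecting $Z_v$ with $y^a\psi^{b-2}$ and $y^{a-1}\psi^{b-1}$ gives \eqref{numbers}.
\end{proof}

\begin{proposition}\label{equal}
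A double bundle with $a=b$ and with a special line appears in \eqref{table}. Each special line has type $(0^a)$, $(0^{a-1},1)$ or $(0,1^{a-1})$, or else $a=2$ and the type is $(0,2)$.
\end{proposition}

\begin{proof}
The case $d=0$ and Lemma \ref{mukai} account for the first two types. Assume \eqref{rest}.

Suppose that $d=a-1$. Then every line has type $(0,1^{a-1})$, and $Z=\P(T_1)=\P(T_2)$. The complete flag bundle of $Z\to W$ has Picard number $a+1$. It is the complete flag bundle of both $p_1$ and $p_2$. Each of these structures gives $a$ $\P^1$-fibrations, of which $a-1$ are common. By Theorem \ref{recog}(1), $W$ is homogeneous.

Suppose that $d=a$. By \eqref{anti} we have $n_{a-1}=0$, so \eqref{numbers} gives $ae_1-1=\mu(a-1)e_1$. Thus $\mu\ge1$. Exchanging the projections replaces $\mu$ by $1/\mu$. Hence $\mu=e_1=n_a=1$.

Let $J\subset\cG_1$ be the divisor of special $1$-lines. It is smooth over $Y_1$, because $Z$ is. As $n_a=1$, its fibres are smooth hyperplane sections of $\Gr(2,a+1)$. So $J$ is defined by an alternating form on $V$ with values in a line bundle. The form has corank at most one everywhere, since a plane in its kernel would be a singular point of a fibre.

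On a nonspecial line of $Y_1$ we have $V\simeq\O(1)\oplus\O^a$ up to a twist. Since $a\ge2$, this bundle is not self-dual up to a twist. So $a$ is even, and the kernel of the form is a line subbundle. Twist $V$ so that the kernel is $\O$, and write
\begin{equation}\label{ext}
0\to\O\to V\to V'\to0 .
\end{equation}

The section $\Sigma=\P(\O)$ of $p_1$ is the locus where the fibres of $Z\to W$ have dimension $a-1$. By symmetry it is also a section of $p_2$. On $\Sigma$ the classes $x$ and $y$ are proportional. By Corollary \ref{integral}, each has minimal degree one on rational curves, so they are equal. It follows that on a nonspecial line $V\simeq\O(1)\oplus\O^a$ with no twist, and $V'\simeq\O(1)\oplus\O^{a-1}$. Since $V'$ is self-dual up to a twist, $a=2$. The special lines have type $(0,2)$.

Now $J=\P(V')$ has Picard number two. By Lemma \ref{blowup}, with the projections exchanged, $J$ is the exceptional divisor of a blowup. So it has a second $\P^1$-fibration $q$, whose fibres map to the special lines of $Y_1$. On these fibres $T_{J/Y_1}$ has degree $2-5=-3$. By Theorem \ref{recog}(1), $J=G_2(1,2)$ and $Y_1=G_2(1)$. In particular $\dim W=7$.

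Since $V'$ has degree one on lines, $\O_{\P(V')}(1)$ has degree $-2$ on the fibres of $q$. Comparing degrees on both families of fibres gives $\O_{\P(V')}(1)\simeq\Omega_q$. This determines $V'$, and
\[
\operatorname{Ext}^1(V',\O)=H^1(J,\Omega_q)=k .
\]
On a special line $V'$ contains $\O(2)$, while $V\simeq\O(1)^2\oplus\O(-1)$. So \eqref{ext} does not split. Hence there is at most one such $W$.

Finally, a chain class in $G_2^\dagger$ has $a=b=d_1=d_2=2$ and dimension at most $7$. It has a special line, since otherwise it would be the eightfold $A_4(2,3)$ by Lemma \ref{uniform}. So it is the sevenfold just described, and $W=G_2^\dagger$.
\end{proof}

\section{Classification when there is no special line}

We reduce this case to the previous one by constructing a new variety which contains quadrics.

\begin{proposition}\label{none}
A double bundle without special lines is homogeneous.
\end{proposition}

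\begin{proof}
We have $d_1\ge a$ and $d_2\ge b$. By Proposition \ref{bound} we may assume that $d_1=a$; we do not assume $a\geq b$ here. All $2$-lines then have type $(1^a)$, so $T_1$ is a twist of a bundle $R$ pulled back from $Y_2$.

Put $U=\P(T_1)$ and $Y'=\P_{Y_2}(R)$. There is a $\P^b$-bundle $p:U\to Y'$ whose relative tangent bundle is the pullback of $T_2$. There is also the universal line $q:U\to\cG_1$. The bundle $\Omega_q$ restricts to $\O(1)$ on the fibres of $p$.

Let $\Gamma=U\times_{\cG_1}U$, and let $\delta\simeq U$ be the diagonal. Via the first projection we have $\Gamma=\P(K)$, where $K^\vee=\mathrm{pr}_{1*}\O(\delta)\otimes\Omega_q$. There is an exact sequence
\[
0\to\Omega_q\to K^\vee\to\O\to0,
\]
so $K^\vee$ restricts to $\O(1)\oplus\O$ on the fibres of $p$. Put $V^\sharp=(p_*K^\vee)^\vee$, a bundle of rank $b+2$. The Euler sequence of $p$ gives
\begin{equation}\label{sharp}
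0\to K\to p^*V^\sharp\to T_q\otimes T_2\to0 .
\end{equation}

The induced morphism $\Gamma\to W^\sharp=\P(V^\sharp)$ is the blowup of a section over $Y'$. It maps $\delta$ to that section by $p$, and it is an isomorphism elsewhere. Its fibres are thus preserved when the two factors of $\Gamma$ are exchanged. By rigidity this involution descends to $W^\sharp$. So $W^\sharp$ has two $\P^{b+1}$-bundle structures over $Y'$.

Let $\ell$ be a fibre of $q$, that is, a $1$-line of $W$, and let $(m_1,\dots,m_b)$ be its type. Each ruling of $\ell\times\ell\subset\Gamma$ gives lines in the fibres of one projection of $W^\sharp$, and these lines are not contracted by the other projection. So $W^\sharp$ is as in Definition \ref{def}, and $\ell\times\ell$ is a quadric. We have $K|_\ell\simeq\O(1)^2$, and \eqref{sharp} gives
\[
p^*V^\sharp|_\ell\simeq\O(1)^2\oplus\bigoplus_j\O(2-m_j).
\]
The rulings of this quadric therefore have type $(0,m_1-1,\dots,m_b-1)$.

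Apply Proposition \ref{equal} to the chain class of $W^\sharp$ containing the quadric. We find that $(m_j)$ is $(1^b)$, $(1^{b-1},2)$ or $(2^b)$, or that $b=1$ and $m_1=3$. Each of these is determined by its sum $d_2$, so all $1$-lines of $W$ have the same type. Lemma \ref{uniform} completes the proof.
\end{proof}

\section{Classification when $a>b$}

Theorem \ref{class} is now proved when $a=b$, which covers all maps of simple type. It is also proved when $\min(a,b)=1$, since a special line then forces $d=0$. The next proposition treats the only remaining case. We keep the notation of Section 4.

\begin{proposition}
Suppose that $a>b\ge2$, that $W$ has a special line, and that \eqref{rest} holds. Then $W=B_3(1,3)$.
\end{proposition}

\begin{proof}
\emph{Case $d=a-1$.} Every $2$-line has type $(0,1^{a-1})$, and $Z=\P(T_2)$. By \eqref{local}, $\pi:D_v\to\cC_v$ is a $\P^1$-fibration. Its fibres map isomorphically to lines of $F_v$, so it is a $\P^1$-bundle.

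A chain class of $D_v$ is the preimage of a smooth subvariety of $F_v=\P^a$. By Lemma \ref{chain}, the normal bundle of this subvariety is trivial on some line. It is also ample, so it has rank zero. Thus $D_v$ is a double bundle with fibre dimensions $(1,b-1)$ and second base $\P^a$, and it appears in \eqref{table}. Since $b<a$, it is $C_n(1,2)$, with $a=2n-1$ and $b=a-1$.

So the fibres of $Z\subset\P(T_1)$ over $W$ are hyperplanes. By Lemma \ref{contact}, $V$ is self-dual up to a twist. On a line it is a twist of $\O^2\oplus\O(-1)^{a-1}$, so $a=3$ and $b=2$. Now $Z$ is both the isotropic flag bundle of $p_1$ and the complete flag bundle of $p_2$. It has Picard number three and three $\P^1$-fibrations. Hence $W$ is homogeneous, and it is $B_3(1,3)$.

\emph{Case $d=a$.} We show that this case does not occur. Proposition \ref{bound} gives $b=a-1$, so $a\geq3$. Put $\tau=n_{a-1}/n_a$. By \eqref{numbers},
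\begin{equation}\label{tau}
a-1/e_1=\mu(a-2+\tau).
\end{equation}
By \eqref{anti} we have $n_{a-2}=-n_{a-1}$ and $n_{a-3}=-n_a$, and all other $n_i$ with $i\ne a,a-1$ vanish.

Restrict the Grothendieck relation $\psi^b-ay\psi^{b-1}+\dots=0$ of $D_v\to\P^a$ to $Z_v$. Substitute $\psi=\mu(y+y')$ and divide by $\mu^b$. This gives a numerical relation
\[
\sum_{i=0}^{a-1}f_iy^iy'^{\,a-1-i}=0,\qquad f_i\in\mathbb Q,\quad f_0=1,\quad f_1=a-1-a/\mu .
\]
Put $f_{-1}=f_a=0$. Multiplying the relation by $y^{a-m}y'^{\,m-2}$, we get
\begin{equation}\label{rec}
f_m+\tau f_{m-1}-\tau f_{m-2}-f_{m-3}=0\qquad(2\le m\le a).
\end{equation}

Let $a=3$. Then $n_3=e_1$, and $1+\tau>0$ by \eqref{tau}. The two equations \eqref{rec} give $f_2=1$ and $\tau f_1=\tau-1$. The latter says that $\mu(1+\tau)=3\tau$. So \eqref{tau} becomes $3e_1-1=3n_2$, which is impossible in integers.

Let $a\ge4$. By \eqref{numbers}, the numerator of $\mu$ divides both $e_1$ and $ae_1-1$. Hence $\mu\le1$. It follows that $f_1<0$, and that $\tau\ge1$ by \eqref{tau}. By \eqref{rec}, the number $f_{m+1}+(\tau+1)f_m+f_{m-1}$ is the same for all $0\le m\le a-1$. Write it as $(\tau+3)c$. Then $v_m=f_m-c$ satisfies
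\[
v_{m+1}+(\tau+1)v_m+v_{m-1}=0 .
\]
Since $\tau+1\ge2$, the sequence $|v_m|$ is convex. Its values at $m=-1$ and $m=a$ equal $|c|$. So every $f_m$ lies between $0$ and $2c$. This contradicts $f_0>0>f_1$.
\end{proof}

This completes the proof of Theorem \ref{class}, and with it the proof of Theorem \ref{main}.

\end{document}
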